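\documentclass[preprint,12pt]{elsarticle}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ex}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\fU}{\mathfrak U}

\journal{}

\begin{document}

\begin{frontmatter}

\title{Metric cotype and the Maurey--Pisier theorem for metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the metric cotype of an arbitrary metric space $M$, in the
sense of Mendel and Naor, is the Rademacher cotype of the class of finite
dimensional normed spaces whose finite subsets embed almost isometrically
into $M$. This yields the Maurey--Pisier theorem for metric cotype: if the
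infimal metric cotype $q$ of $M$ exceeds $2$, then every finite subset of
$\ell_q$ embeds almost isometrically into $M$. Mendel and Naor had proved
the case $q=\infty$ for a weak form of metric cotype.

We also show that the infimal metric cotype never lies strictly between $1$
and $2$, and that the $p$-Wasserstein space over a Hilbert space has metric
cotype $\max\{p,2\}$ for $1<p<\infty$.
\end{abstract}

\begin{keyword}
metric cotype \sep Maurey--Pisier theorem \sep finite representability
\sep Wasserstein space
\MSC 46B85 \sep 46B07 \sep 30L05
\end{keyword}

\end{frontmatter}

\section{Introduction}

Type and cotype are the basic invariants of the local theory of Banach
spaces. A theorem of B. Maurey and G. Pisier \cite{MP} explains what they
measure. If $X$ is an infinite dimensional Banach space, $p(X)$ is the
supremum of its types and $q(X)$ is the infimum of its cotypes, then
$$\ell_{p(X)}\mbox{ and }\ell_{q(X)}\mbox{ are finitely representable in }X.$$

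M. Mendel and A. Naor \cite{MN} found a definition of cotype which makes
sense in every metric space $M$, and which agrees with the usual one in
Banach spaces. Write $q(M)$ for the infimum of the metric cotypes of $M$.
They also extended the endpoint case of the Maurey--Pisier theorem: if $M$
has no finite weak metric cotype with exponent $2$, then it contains all
finite metric spaces with distortion arbitrarily close to $1$. This is the
counterpart of the theorem of J. Bourgain, V. Milman and H. Wolfson
\cite{BMW} that a metric space without non-trivial metric type contains the
Hamming cubes.

There remains the problem of whether the Maurey--Pisier theorem holds when
$q(M)$ is finite. To our knowledge, no result of this kind was available
for general metric spaces. In this paper we solve the problem. Call a normed
space \emph{finitely representable} in $M$ if all its finite subsets embed
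into $M$, after rescaling, with distortion arbitrarily close to $1$.

\begin{theorem}\label{main}
For every metric space $M$, exactly one of the following holds:
\begin{enumerate}
\item[(1)] $q(M)=1$, and $\R$ is not finitely representable in $M$;
\item[(2)] $q(M)=2$, and $\R$ is finitely representable in $M$;
\item[(3)] $2<q(M)\le\infty$, and $\ell_{q(M)}$ is finitely representable
in $M$.
\end{enumerate}
In cases (2) and (3), if $r>q(M)$, then the finite subsets of $\ell_r$ do
not embed into $M$ with uniformly bounded distortion.
\end{theorem}

The example $M=\R$ shows that $\ell_2$ cannot replace $\R$ in (2).
E. Veomett and K. Wildrick \cite{VW} proved that $q(M)=1$ when $M$ is
bi-Lipschitz equivalent to an ultrametric space, and obtained a partial
converse. Theorem~\ref{main} characterizes the spaces with $q(M)=1$ and
excludes all values in $(1,2)$.

We deduce Theorem~\ref{main} from a formula for the metric cotype constant.
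Let $\cN(M)$ be the class of finite dimensional normed spaces which are
finitely representable in $M$. Let $\Gamma_q^{(p)}$ be the metric cotype $q$
constant with exponent $p$, and let $C_q^{(p)}$ be its linear analogue (see
section 2). Metric cotype proper is the case $p=q$.

\begin{theorem}\label{formula}
Let $M$ be a metric space and $1<p\le q<\infty$. Then
$$\frac14\sup_{E\in\cN(M)}C_q^{(p)}(E)\le\Gamma_q^{(p)}(M)\le
\frac34\sup_{E\in\cN(M)}C_q^{(p)}(E).$$
\end{theorem}

The same method applies to the scaled Enflo type of \cite{MNtype}, and
gives the other half of the Maurey--Pisier theorem. Write $p(M)$ for the
supremum of the scaled Enflo types of $M$.

\begin{theorem}\label{type}
Let $M$ be a metric space. If $p(M)<2$, then $\ell_{p(M)}$ is finitely
representable in $M$.
\end{theorem}

Theorem~\ref{formula} lets us compute metric cotype without looking at maps
from discrete tori. It shows that metric cotype is preserved by finite
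unions, and it has the following consequence.

\begin{theorem}\label{wass}
Let $H\ne\{0\}$ be a separable Hilbert space and $1<p<\infty$. Then the
Wasserstein space $\cP_p(H)$ has metric cotype $\max\{p,2\}$, and no smaller
metric cotype.
\end{theorem}

The proof of Theorem~\ref{formula} is a discrete form of metric
differentiation, which goes back to B. Kirchheim \cite{kirchheim} and to
N. Korevaar and R. Schoen \cite{KS}. The closest earlier use that we know
is due to J. Matou\v sek \cite{matousek}. He started from embeddings with
bounded distortion of the finite subsets of a given normed space, and
improved them to almost isometric embeddings for an equivalent norm. Our
maps only violate an inequality between averages, and they come with no
pointwise upper or lower bounds. We therefore prove a local inequality,
valid for all maps, whose error terms telescope over the scales. Such
telescoping is the standard device of quantitative and coarse
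differentiation \cite{cheeger,EFW}.

The metric cotype inequality involves a scaling parameter $m=m(n)$. Its size
has been studied for Banach spaces \cite{MN,GMN} and under curvature
assumptions \cite{EMN}; see also \cite{universal} for a coarsely universal
Banach space of finite cotype. Theorem~\ref{formula} gives no bound on $m$,
and we show that no general bound exists.

Section 2 contains the definitions. Section 3 transfers inequalities from
$\cN(M)$ to $M$, and section 4 derives Theorem~\ref{formula}. Theorems
\ref{main} and \ref{type} are proved in section 5, and Theorem~\ref{wass} in
section 6. Section 7 deals with the scaling parameter, and section 8 ends
the paper with remarks and questions.

\section{Basic notation}

Normed spaces are real and metric spaces are non-empty. The unit vectors of
$\Z^n$ and of $\Z_m^n$ are $e_1,\dots,e_n$, and
$Q_R=\{-R,\dots,R\}^n\subseteq\Z^n$.

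Let $F$ be a finite subset of a normed space $X$ and let $(M,d)$ be a metric
space. A map $T:F\to M$ has {\it distortion} at most $\lambda$ if, for some
$s>0$,
$$s\|u-v\|\le d(T(u),T(v))\le\lambda s\|u-v\|\qquad(u,v\in F).$$
Let $\lambda(X,M)\in[1,\infty]$ be the infimum of those $\lambda\ge1$ for
which every finite $F\subseteq X$ admits such a map. Thus $X$ is finitely
representable in $M$ iff $\lambda(X,M)=1$.

The class $\cN(M)$ is closed under subspaces. It contains every space which,
for each $\eta>0$, is $(1+\eta)$-isomorphic to a member of $\cN(M)$. A space
$(\R^n,\|\cdot\|)$ belongs to $\cN(M)$ as soon as each box $Q_R$ embeds into
$M$ with distortion arbitrarily close to $1$, because a finite set can be
moved slightly to rational points and then dilated. Finally, $\ell_r$ is
finitely representable in $M$ iff $\ell_r^n\in\cN(M)$ for all $n$. For
$r=\infty$ this says that $M$ contains all finite metric spaces almost
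isometrically.

Throughout, $\delta=(\delta_j)$ is uniformly distributed on $\{-1,1\}^n$ and
$\epsilon=(\epsilon_j)$ is uniformly distributed on $\{-1,0,1\}^n$. For a
random vector $Z$ we put $\|Z\|_{L_p}=(\Ex\|Z\|^p)^{1/p}$. By Jensen's
inequality, deleting terms does not increase $\|\sum_j\delta_ju_j\|_{L_p}$,
and
\begin{equation}\label{ternary}
\frac23\Big\|\sum_j\delta_ju_j\Big\|_{L_p}\le
\Big\|\sum_j\epsilon_ju_j\Big\|_{L_p}\le
\Big\|\sum_j\delta_ju_j\Big\|_{L_p}.
\end{equation}

For a normed space $E$ and $1\le p\le q<\infty$, let $C_q^{(p)}(E)$ and
$T_p(E)$ be the least constants $C,T\in[0,\infty]$ such that
$$\Big(\sum_{j=1}^n\|u_j\|^p\Big)^{\frac1p}\le
Cn^{\frac1p-\frac1q}\Big\|\sum_{j=1}^n\delta_ju_j\Big\|_{L_p},\qquad
\Big\|\sum_{j=1}^n\delta_ju_j\Big\|_{L_p}\le
T\Big(\sum_{j=1}^n\|u_j\|^p\Big)^{\frac1p}$$
for all $n$ and all $u_1,\dots,u_n\in E$. Then $C_q(E)=C_q^{(q)}(E)$ is the
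cotype $q$ constant and $T_p(E)$ is the type $p$ constant. The first is
non-increasing in $q$ and the second is non-decreasing in $p$. We write
$C_q(E;n)$ and $T_p(E;n)$ when only $n$ vectors are allowed. For a class
$\cN$ of spaces, $C_q^{(p)}(\cN)$, $C_q(\cN)$ and $T_p(\cN)$ denote the
suprema over $\cN$.

We use the linear Maurey--Pisier theorem in the following form
\cite{MP,krivine}; see also \cite{MS}. If $X$ is an infinite dimensional
Banach space, then for all $n$ and $\eta>0$ it has subspaces
$(1+\eta)$-isomorphic to $\ell_{p(X)}^n$ and to $\ell_{q(X)}^n$. Here
$q(X)=\infty$ is allowed.

Let $G$ be a finite abelian group and $f:G\to M$. When an exponent $p\ge1$
is fixed, we put
$$D_f(w)=\big(\Ex_x\,d(f(x+w),f(x))^p\big)^{\frac1p}\qquad(w\in G),$$
where $x$ is uniformly distributed on $G$. We have $D_f(-w)=D_f(w)$ and
$D_f(w+w')\le D_f(w)+D_f(w')$.

\begin{definition}[M. Mendel, A. Naor \cite{MN,MNtype}]
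Let $1\le p\le q<\infty$. Then $\Gamma_q^{(p)}(M)$ is the infimum of those
$\Gamma>0$ such that, for every $n$, there is an even $m$ for which all
$f:\Z_m^n\to M$ satisfy
\begin{equation}\label{cotype}
\sum_{j=1}^nD_f\Big(\frac m2e_j\Big)^p\le
\Gamma^pm^pn^{1-\frac pq}\,\Ex\,D_f(\epsilon)^p.
\end{equation}
The constant $\Theta_p(M)$ is defined in the same way from the inequality
\begin{equation}\label{scaled}
\Ex\,D_f\Big(\frac m2\delta\Big)^p\le\Theta^pm^p\sum_{j=1}^nD_f(e_j)^p.
\end{equation}
\end{definition}

The space $M$ has {\it metric cotype} $q$ if
$\Gamma_q(M)=\Gamma_q^{(q)}(M)$ is finite, {\it weak metric cotype} $q$ with
exponent $p<q$ if $\Gamma_q^{(p)}(M)$ is finite, and {\it scaled Enflo type}
$p$ if $\Theta_p(M)$ is finite. The triangle inequality gives
$\Theta_1(M)\le\frac12$. We put
$$q(M)=\inf\{q>1:\Gamma_q(M)<\infty\},\qquad
p(M)=\sup\{p\ge1:\Theta_p(M)<\infty\},$$
with $\inf\emptyset=\infty$. Allowing $q\le1$ would change nothing if $M$
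has at least two points (see section 8).

\section{Transfer of inequalities from normed spaces}

We begin by recognizing a seminorm from its behavior on three-term
progressions. Statements of this kind are known for convex sets; compare
\cite{FL}. We need a version for $\Z^n$.

\begin{lemma}\label{affine}
Let $\rho$ be a finite-valued pseudometric on $\Z^n$ such that
\begin{equation}\label{mid}
\rho(x-v,x)=\rho(x,x+v)=\frac12\rho(x-v,x+v)\qquad(x,v\in\Z^n).
\end{equation}
Then there is a seminorm $N$ on $\R^n$ with $\rho(x,y)=N(y-x)$ for all
$x,y\in\Z^n$.
\end{lemma}

{\bf Proof.} Put $N_x(v)=\rho(x,x+v)$. Applying (\ref{mid}) with center
$x+v$, we get $N_x(2v)=2N_x(v)$. Hence $N_x(tv)=tN_x(v)$ whenever $t$ is a
power of $2$. For such $t$ and any $x,v,w$,
$$\begin{aligned}
t\rho(x+tv,x+tv+w)&=\rho(x+tv,x+tv+tw)\\
&\le\rho(x+tv,x)+\rho(x,x+t(v+w))\\
&=tN_x(v)+tN_x(v+w).
\end{aligned}$$
So, with $y=x+w$,
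$$\begin{aligned}
t|N_x(v)-N_y(v)|&=|\rho(x,x+tv)-\rho(y,y+tv)|\\
&\le\rho(x,y)+\rho(x+tv,y+tv)\\
&\le N_x(w)+N_x(v)+N_x(v+w).
\end{aligned}$$
The last line does not depend on $t$. Therefore $N=N_x$ does not depend on
$x$, and it is even and subadditive.

For $1\le k\le t$, with $t$ a power of $2$, we have
$$tN(v)=N(tv)\le N(kv)+(t-k)N(v)\le tN(v).$$
Thus $N(kv)=kN(v)$. Now $N$ extends to $\mathbb Q^n$ by homogeneity. Since
$N(v)\le\sum_j|v_j|N(e_j)$, it extends to $\R^n$ by continuity.
\hfill$\Box$

\medskip
For the rest of this section we fix a metric space $(M,d)$, an exponent
$p>1$ and a dimension $n$.

\begin{definition}
A pair of finitely supported functions $\alpha,\beta:\Z^n\to[0,\infty)$ is
{\it admissible} if the support of $\beta$ generates the group $\Z^n$, and
$$\sum_a\alpha(a)\|La\|^p\le\sum_b\beta(b)\|Lb\|^p$$
for every $E\in\cN(M)$ and every linear map $L:\R^n\to E$.
\end{definition}

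For $g:\Z^n\to M$ and $x,v\in\Z^n$, define the {\it defect}
$$\Delta_g(x,v)=\frac{d(g(x-v),g(x))^p+d(g(x),g(x+v))^p}{2}
-\Big(\frac{d(g(x-v),g(x+v))}{2}\Big)^p.$$
It is non-negative. Indeed, for non-negative $a,b,c$ with $c\le a+b$, strict
convexity of $t\mapsto t^p$ gives
\begin{equation}\label{strict}
\frac{a^p+b^p}{2}\ge\Big(\frac c2\Big)^p,\quad\mbox{with equality iff }
a=b=\frac c2.
\end{equation}

The next lemma is the main step. It assumes nothing about the map $g$.

\begin{lemma}\label{local}
Let $(\alpha,\beta)$ be admissible and $\gamma>0$. There is a positive
integer $R$ such that every $g:\Z^n\to M$ satisfies
$$\sum_a\alpha(a)d(g(a),g(0))^p\le(1+\gamma)\sum_b\beta(b)d(g(b),g(0))^p
+R\sum_{x,v\in Q_R}\Delta_g(x,v).$$
\end{lemma}

{\bf Proof.} Suppose that for each $R$ the inequality fails for some $g_R$.
The left-hand side is then positive; call it $s_R^p$. Put
$\rho_R(x,y)=d(g_R(x),g_R(y))/s_R$. We have
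\begin{equation}\label{normal}
\sum_a\alpha(a)\rho_R(0,a)^p=1,\qquad
\sum_b\beta(b)\rho_R(0,b)^p\le\frac1{1+\gamma},
\end{equation}
and $s_R^{-p}\Delta_{g_R}(x,v)\le1/R$ for $x,v\in Q_R$. Fix a free
ultrafilter $\fU$ on the positive integers and let $\rho=\lim_\fU\rho_R$.
This is a pseudometric on $\Z^n$ with values in $[0,\infty]$.

{\sl Step 1. The identities (\ref{mid}) hold in $[0,\infty]$.} Fix $x,v$ and
put
$$a_R=\rho_R(x-v,x),\qquad b_R=\rho_R(x,x+v),\qquad c_R=\rho_R(x-v,x+v).$$
Then $c_R\le a_R+b_R$ and $\frac12(a_R^p+b_R^p)-(c_R/2)^p\to0$. Let
$h_R=\max\{a_R,b_R\}$. If $\lim_\fU h_R<\infty$, the three limits are finite
and (\ref{mid}) follows from (\ref{strict}). If $\lim_\fU h_R=\infty$, apply
(\ref{strict}) to the limits of $a_R/h_R$, $b_R/h_R$ and $c_R/h_R$. These
limits must be $1$, $1$ and $2$. So all three terms of (\ref{mid}) are
infinite.

{\sl Step 2. The pseudometric $\rho$ is finite.} Let
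$S=\{x:\rho(0,x)<\infty\}$. By (\ref{normal}), $S$ contains the support of
$\beta$. If $x\in S$, then (\ref{mid}) with centers $0$ and $x$ gives
$-x\in S$ and $2x\in S$. If $x,y\in S$, then (\ref{mid}) with center $x+y$
gives
$$\rho(2x,x+y)=\frac12\rho(2x,2y)<\infty,$$
so $x+y\in S$. Thus $S$ is a subgroup, and $S=\Z^n$.

{\sl Step 3. The limit is a member of $\cN(M)$.} By Lemma~\ref{affine},
$\rho(x,y)=N(y-x)$ for a seminorm $N$. Let $E$ be the normed space
$\R^n/\{N=0\}$ and let $L$ be the quotient map. Choose
$J\subseteq\{1,\dots,n\}$ such that the vectors $Le_j$, $j\in J$, form a
basis of $E$. Then $N$ is a norm on $\R^J$, and $E$ is isometric to
$(\R^J,N)$. On any finite subset of $\Z^J$, the pseudometrics $\rho_R$
converge along $\fU$ to the metric of this norm. So the distortion of $g_R$
on that subset tends to $1$ along $\fU$. Hence $E\in\cN(M)$.

Passing to the limit in (\ref{normal}) and using admissibility, we obtain
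$$1=\sum_a\alpha(a)\|La\|^p\le\sum_b\beta(b)\|Lb\|^p\le\frac1{1+\gamma},$$
a contradiction. \hfill$\Box$

\medskip
When Lemma~\ref{local} is averaged over translations and scales, the defects
cancel.

\begin{theorem}\label{transfer}
Let $(\alpha,\beta)$ be admissible and $\eta>0$. There is $k_0$ such that,
for every integer $k\ge k_0$, every finite abelian group $G$, every
homomorphism $\varphi:\Z^n\to G$ and every $f:G\to M$,
$$\sum_a\alpha(a)D_f(k\varphi(a))^p\le
(1+\eta)k^p\sum_b\beta(b)D_f(\varphi(b))^p.$$
\end{theorem}

{\bf Proof.} Write $D(v)=D_f(\varphi(v))$ and
$$A(k)=\Big(\sum_a\alpha(a)D(ka)^p\Big)^{\frac1p},\qquad
B=\Big(\sum_b\beta(b)D(b)^p\Big)^{\frac1p}.$$
The function $D$ is even and subadditive, and the support of $\beta$
generates $\Z^n$. Hence $D(v)\le c_vB$, where $c_v$ depends only on $v$,
$\beta$ and $p$. For $i\ge0$ put
$$W_i(v)=2^{-ip}D(2^iv)^p.$$
By subadditivity, $W_i(v)$ is non-increasing in $i$.

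Let $\gamma=\eta/3$ and take $R$ from Lemma~\ref{local}. For $z\in G$,
consider the map $g_{z,i}(y)=f(z+2^i\varphi(y))$. Averaging over $z$, we get
$$\Ex_z\,\Delta_{g_{z,i}}(x,v)=D(2^iv)^p-2^{-p}D(2^{i+1}v)^p
=2^{ip}\big(W_i(v)-W_{i+1}(v)\big).$$
So Lemma~\ref{local} gives
$$\sum_a\alpha(a)W_i(a)\le(1+\gamma)\sum_b\beta(b)W_i(b)
+R|Q_R|\sum_{v\in Q_R}\big(W_i(v)-W_{i+1}(v)\big).$$
Now average over $i=0,\dots,I-1$ and use $W_I\le W_i\le W_0$. We find that
$$2^{-Ip}A(2^I)^p\le
\Big(1+\gamma+\frac{R|Q_R|}{I}\sum_{v\in Q_R}c_v^p\Big)B^p.$$
Fix $I$, independent of $G$, $\varphi$ and $f$, so large that the
coefficient of $B^p$ is at most $1+2\gamma$.

By Minkowski's inequality, $A$ is subadditive. Also $A(1)\le cB$ with
$c=(\sum_a\alpha(a)c_a^p)^{1/p}$. Dividing $k$ by $2^I$ with remainder, we
obtain
$$A(k)\le\frac k{2^I}A(2^I)+2^IA(1)\le
\big((1+2\gamma)^{\frac1p}k+2^Ic\big)B.$$
Since $2\gamma<\eta$, the last coefficient is at most $(1+\eta)^{1/p}k$ for
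all large $k$. \hfill$\Box$

\section{Metric cotype and scaled Enflo type of a metric space}

For the lower bounds we use a piecewise linear substitute for the
exponential test maps of \cite{MN}. Let $m$ be even. For $t\in\Z_m$, let
$|t|\in\{0,\dots,m/2\}$ be the distance from $t$ to $0$ in the cycle.

\begin{lemma}\label{tent}
Let $p\ge1$, let $u_1,\dots,u_n$ be vectors in a normed space, and define
$h(x)=\sum_j|x_j|u_j$ for $x\in\Z_m^n$. Then
\begin{enumerate}
\item[(i)] $D_h(\frac m2e_j)\ge\frac m4\|u_j\|$;
\item[(ii)] $\Ex\,D_h(\epsilon)^p=\|\sum_j\epsilon_ju_j\|_{L_p}^p$;
\item[(iii)] $D_h(\frac m2a)\ge\frac m4\|\sum_j\delta_ju_j\|_{L_p}$ for
every $a\in\{-1,1\}^n$;
\item[(iv)] $D_h(e_j)=\|u_j\|$.
\end{enumerate}
\end{lemma}

{\bf Proof.} Let $x$ be uniformly distributed on $\Z_m^n$ and put
$$\xi_j=\Big|x_j+\frac m2\Big|-|x_j|=\frac m2-2|x_j|.$$
The $\xi_j$ are independent. They are symmetric, since adding $m/2$ to $x_j$
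changes the sign of $\xi_j$. The trapezoid rule overestimates the integral
of a convex function, so
$$\Ex|\xi_j|\ge\frac2m\int_0^{m/2}\Big|\frac m2-2t\Big|\,dt=\frac m4.$$
Now (i) follows at once. For (iii), note that $(\xi_j)$ has the law of
$(\delta_j|\xi_j|)$ with independent signs, and apply Jensen's inequality
conditionally on the signs.

Since $m$ is even, a step in the cycle changes $|t|$ by exactly $1$. This
gives (iv). It also shows that $|x_j+\epsilon_j|-|x_j|$ has absolute value
$|\epsilon_j|$. This variable changes sign under the measure preserving map
$(x_j,\epsilon_j)\mapsto(x_j+\epsilon_j,-\epsilon_j)$. So it is uniformly
distributed on $\{-1,0,1\}$, and (ii) follows by independence. \hfill$\Box$

\begin{lemma}\label{lower}
Let $1\le p\le q<\infty$ and let $E$ be a normed space with
$\lambda(E,M)<\infty$. Then
$$C_q^{(p)}(E)\le4\lambda(E,M)\Gamma_q^{(p)}(M),\qquad
T_p(E)\le4\lambda(E,M)\Theta_p(M).$$
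\end{lemma}

{\bf Proof.} Let $\lambda>\lambda(E,M)$, $\Gamma>\Gamma_q^{(p)}(M)$ and
$u_1,\dots,u_n\in E$. Choose $m$ for which (\ref{cotype}) holds. The map $h$
of Lemma~\ref{tent} has finite range, and this range embeds into $M$ with
distortion at most $\lambda$. Hence $h$ satisfies (\ref{cotype}) with
constant $\lambda\Gamma$. By (i), (ii) and (\ref{ternary}),
$$4^{-p}\sum_j\|u_j\|^p\le
(\lambda\Gamma)^pn^{1-\frac pq}\Big\|\sum_j\delta_ju_j\Big\|_{L_p}^p.$$
This proves the first inequality. The second follows in the same way from
(\ref{scaled}), (iii) and (iv). \hfill$\Box$

\medskip
{\bf Proof of Theorem~\ref{formula}.} The lower bound is
Lemma~\ref{lower}. For the upper bound, let
$C_q^{(p)}(\cN(M))<C<\infty$ and fix $n$. Put
$$\alpha(e_j)=1\quad(1\le j\le n),\qquad
\beta(b)=3^{-n}\Big(\frac{3C}{2}\Big)^pn^{1-\frac pq}
\quad(b\in\{-1,0,1\}^n),$$
and let $\alpha,\beta$ vanish elsewhere. By (\ref{ternary}) this pair is
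admissible. Given $\eta>0$, take $k_0$ from Theorem~\ref{transfer}. Apply
that theorem with any even $m\ge2k_0$, with $k=m/2$, and with the quotient
map $\varphi:\Z^n\to\Z_m^n$. The conclusion is (\ref{cotype}) with
$\Gamma=\frac34(1+\eta)^{1/p}C$. \hfill$\Box$

\begin{theorem}\label{typeformula}
Let $M$ be a metric space and $1<p<\infty$. Then
$$\frac14T_p(\cN(M))\le\Theta_p(M)\le\frac12T_p(\cN(M)).$$
\end{theorem}

{\bf Proof.} The lower bound is again Lemma~\ref{lower}. If
$T_p(\cN(M))<T<\infty$, put $\alpha=2^{-n}$ on $\{-1,1\}^n$ and
$\beta(e_j)=T^p$, with zero values elsewhere. This pair is admissible, and
Theorem~\ref{transfer} with $k=m/2$ gives (\ref{scaled}) with
$\Theta=\frac12(1+\eta)^{1/p}T$. \hfill$\Box$

\section{Finite representability of $\ell_q$ in metric spaces}

The class $\cN(M)$ need not consist of the subspaces of a single Banach
space. So we first extend the linear Maurey--Pisier theorem to classes. The
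arguments for the next three lemmas are standard in the linear theory (see
\cite{MS}); we include them because the constants must be uniform.

\begin{lemma}\label{rearrange}
Let $1\le r\le s<\infty$ and $\gamma s>1$. Suppose that, for all $k$ and all
$u_1,\dots,u_k\in E$,
$$\min_{j\le k}\|u_j\|\le
Kk^{-\gamma}\Big\|\sum_{j\le k}\delta_ju_j\Big\|_{L_r}.$$
Then $C_s(E)\le K(\sum_{k\ge1}k^{-\gamma s})^{1/s}$.
\end{lemma}

{\bf Proof.} Arrange $u_1,\dots,u_n$ in order of decreasing norm. Then
$\|u_k\|\le Kk^{-\gamma}\|\sum_{j\le n}\delta_ju_j\|_{L_s}$ for each $k$.
Sum the $s$-th powers. \hfill$\Box$

\begin{lemma}\label{submult}
Let $r,s\in[1,\infty)$, $\theta>0$, and let $N\ge2$ be an integer. There is
$K=K(r,s,\theta,N)<\infty$ such that, for every normed space $E$,
\begin{enumerate}
\item[(1)] if $\frac1s<\frac1r-\theta$ and $C_r(E;N)\le N^\theta$, then
$C_s(E)\le K$;
\item[(2)] if $\frac1s>\frac1r+\theta$ and $T_r(E;N)\le N^\theta$, then
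$T_s(E)\le K$.
\end{enumerate}
\end{lemma}

{\bf Proof.} Split $kl$ vectors into $k$ blocks of size $l$. Multiplying the
blocks by new independent signs does not change the law of the random sum.
Hence $C_r(E;kl)\le C_r(E;k)C_r(E;l)$, and the same holds for $T_r$. Choosing
$t$ with $N^{t-1}<k\le N^t$, we get $C_r(E;k)\le(Nk)^\theta$ in case (1) and
$T_r(E;k)\le(Nk)^\theta$ in case (2).

In case (1), apply Lemma~\ref{rearrange} with $\gamma=\frac1r-\theta$.

In case (2), let $\sum_j\|u_j\|^s=1$, with the norms decreasing, so that
$\|u_j\|\le j^{-1/s}$. The random sum over $2^i\le j<2^{i+1}$ has $L_r$-norm
at most $N^\theta2^{i(\theta+1/r-1/s)}$. These bounds are summable in $i$,
and the $L_s$-norm is at most the $L_r$-norm because $s<r$. \hfill$\Box$

\begin{lemma}\label{class}
Let $\cN$ be a class of finite dimensional normed spaces, and put
$$q=\inf\{r\ge2:C_r(\cN)<\infty\},\qquad
p=\sup\{r\in[1,2]:T_r(\cN)<\infty\}.$$
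If $q>2$, then for all $n$ and $\eta>0$ some member of $\cN$ has a subspace
$(1+\eta)$-isomorphic to $\ell_q^n$. If $p<2$, the same holds for
$\ell_p^n$.
\end{lemma}

{\bf Proof.} Suppose that $2<q\le\infty$. Choose $r_k\in(2,q)$ increasing to
$q$, and $E_k\in\cN$ with $C_{r_k}(E_k)>k$. Let $X$ be the ultraproduct of
the $E_k$ along a free ultrafilter $\fU$. For fixed $r$ and $N$ we have
$C_r(X;N)=\lim_\fU C_r(E_k;N)$. In particular, $X$ has cotype $r$ for every
finite $r>q$.

Assume that $X$ has cotype $r$ for some $r\in[2,q)$. Pick $s\in(r,q)$, then
$\theta>0$ with $\frac1s<\frac1r-\theta$, and then $N\ge2$ with
$N^\theta>C_r(X)$. For $\fU$-almost all $k$ we have
$C_r(E_k;N)\le N^\theta$, and so $C_s(E_k)\le K$ by Lemma~\ref{submult}. But
for large $k$ we have $r_k\ge s$, and hence
$C_s(E_k)\ge C_{r_k}(E_k)>k$. This is a contradiction.

Thus $X$ does not have cotype $2$, so it is infinite dimensional, and
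$q(X)=q$. By the Maurey--Pisier theorem, $X$ contains almost isometric linear
copies of $\ell_q^n$. Every finite dimensional subspace of $X$ is almost
isometric to a subspace of some $E_k$ (see \cite{heinrich}). This proves the
first assertion.

If $p<2$, choose $r_k\in(p,2)$ decreasing to $p$ and $E_k\in\cN$ with
$T_{r_k}(E_k)>k$. The ultraproduct $X$ has type $r$ for $r=1$ and for
$1\le r<p$. Suppose it has type $r\in(p,2]$. Pick $s\in(p,r)$, $\theta>0$
with $\frac1s>\frac1r+\theta$, and $N\ge2$ with $N^\theta>T_r(X)$. Part (2)
of Lemma~\ref{submult} bounds $T_s(E_k)$ for $\fU$-almost all $k$, whereas
$T_s(E_k)\ge T_{r_k}(E_k)>k$ for large $k$. So $X$ is infinite dimensional,
$p(X)=p$, and we conclude as before. \hfill$\Box$

\medskip
{\bf Proof of Theorem~\ref{main}.} If $\R\notin\cN(M)$, then $\cN(M)$
contains only the zero space. Theorem~\ref{formula} gives $\Gamma_q(M)=0$
for every $q>1$, so $q(M)=1$.

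Suppose that $\R\in\cN(M)$. Taking $u_1=\dots=u_n=1$, we see that
$C_q(\R)=\infty$ for $q<2$. By Theorem~\ref{formula},
$$q(M)=\inf\{r\ge2:C_r(\cN(M))<\infty\}\ge2.$$
If $q(M)>2$, then Lemma~\ref{class} shows that $\ell_{q(M)}^n\in\cN(M)$ for
every $n$. This proves the trichotomy.

Finally, let $2\le q(M)<q<r\le\infty$. Then $0<\Gamma_q(M)<\infty$ by
Theorem~\ref{formula} and the monotonicity of $C_q$. The unit vector basis
gives $C_q(\ell_r^n)\ge n^{1/q-1/r}$. So Lemma~\ref{lower} yields
\begin{equation}\label{distortion}
\lambda(\ell_r^n,M)\ge\frac{n^{\frac1q-\frac1r}}{4\Gamma_q(M)},
\end{equation}
which tends to infinity with $n$. \hfill$\Box$

\medskip
{\bf Proof of Theorem~\ref{type}.} If $p(M)<2$, then
Theorem~\ref{typeformula} gives
$p(M)=\sup\{r\in[1,2]:T_r(\cN(M))<\infty\}$. Apply Lemma~\ref{class}.
\hfill$\Box$

\medskip
It follows that $q(M)$ is a distortion exponent.

\begin{corollary}
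If $2<q(M)\le r\le\infty$, then
$\lambda(\ell_r^n,M)=n^{\frac1{q(M)}-\frac1r+o(1)}$ as $n\to\infty$.
\end{corollary}

{\bf Proof.} The identity from $\ell_r^n$ to $\ell_{q(M)}^n\in\cN(M)$ gives
the upper bound. For $r>q(M)$, the lower bound is (\ref{distortion}) with
$q$ close to $q(M)$. \hfill$\Box$

\medskip
The next corollary shows that the exponent in (\ref{cotype}) does not affect
the critical value. Together with the case $q(M)=\infty$ of
Theorem~\ref{main}, it recovers the endpoint theorem of Mendel and Naor.

\begin{corollary}\label{exponent}
Let $M$ be a metric space and $1<p\le q<s<\infty$. Then
$$\Gamma_q(M)<\infty\ \Rightarrow\ \Gamma_q^{(p)}(M)<\infty\ \Rightarrow\
\Gamma_s(M)<\infty.$$
Hence $\inf\{q\ge p:\Gamma_q^{(p)}(M)<\infty\}=\max\{p,q(M)\}$.
\end{corollary}

{\bf Proof.} By Theorem~\ref{formula}, it is enough to compare the linear
constants uniformly in $E$. The inequalities of H\"older and Kahane give
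$C_q^{(p)}(E)\le K_{p,q}C_q(E)$. Lemma~\ref{rearrange} with $r=p$ and
$\gamma=1/q$ gives $C_s(E)\le K'_{q,s}C_q^{(p)}(E)$. \hfill$\Box$

\section{Applications to unions, quotients and Wasserstein spaces}

For finite unions we combine Theorem~\ref{formula} with a Ramsey argument in
the spirit of \cite{matousek}.

\begin{theorem}
Let a metric space $M$ be the union of subspaces $M_1,\dots,M_k$. Then
$\cN(M)=\bigcup_i\cN(M_i)$. Consequently, for $1<q<\infty$,
$$\Gamma_q(M)\le3\max_i\Gamma_q(M_i).$$
\end{theorem}

{\bf Proof.} Let $E=(\R^n,\|\cdot\|)\in\cN(M)$ and fix $R$. By Gallai's
theorem (see \cite{GRS}), there is $R'$ such that every $k$-coloring of
$Q_{R'}$ has a monochromatic subset $x+tQ_R$ with $t\ge1$. Embed $Q_{R'}$
into $M$ with distortion at most $1+1/R$, and color each point by an index
$i$ such that its image lies in $M_i$. We get an embedding of $Q_R$ into
some $M_i$ with distortion at most $1+1/R$. One index $i$ occurs for
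infinitely many $R$, and then $E\in\cN(M_i)$. The reverse inclusion is clear,
and the estimate follows from Theorem~\ref{formula}. \hfill$\Box$

\medskip
Let $q\ge2$ and $K\ge1$. A normed space is {\it $q$-uniformly convex} with
constant $K$ if all its vectors $a,b$ satisfy
\begin{equation}\label{convex}
\Big\|\frac{a+b}2\Big\|^q+K^{-q}\Big\|\frac{a-b}2\Big\|^q\le
\frac{\|a\|^q+\|b\|^q}2.
\end{equation}
For $1<p<\infty$, the space $L_p$ is $\max\{p,2\}$-uniformly convex with
constant $\max\{1,(p-1)^{-1/2}\}$ (see \cite{BCL}). The following criterion
involves only four points at a time.

\begin{lemma}\label{star}
Suppose that, for all $x_0,x_1,x_2,x_3\in M$ and $\eta>0$, there are vectors
$U_1,U_2,U_3$ in some $q$-uniformly convex space with constant $K$ such that
$$\|U_i\|\le(1+\eta)d(x_0,x_i),\qquad\|U_i-U_j\|\ge d(x_i,x_j)
\qquad(1\le i,j\le3).$$
Then $\Gamma_q(M)\le\frac34K$.
\end{lemma}

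{\bf Proof.} Let $E\in\cN(M)$ and $u,v\in E$. Embed $\{0,u,v,-v\}$ into $M$
with distortion at most $1+\eta$, and apply the hypothesis with $x_0$ the
image of $0$. Put $\kappa=(1+\eta)^{-2}$. After rescaling, we obtain vectors
$U,V,V'$ with $\|U\|\le\|u\|$, $\|V\|\le\|v\|$, $\|V'\|\le\|v\|$ and
$$\|U-V\|\ge\kappa\|u-v\|,\quad\|U-V'\|\ge\kappa\|u+v\|,\quad
\|V-V'\|\ge2\kappa\|v\|.$$
Applying (\ref{convex}) to $V$ and $-V'$, we get
$\|V+V'\|\le2K(1-\kappa^q)^{1/q}\|v\|$. Therefore
$$\|U+V\|\ge\|U-V'\|-\|V+V'\|\ge
\kappa\|u+v\|-2K(1-\kappa^q)^{\frac1q}\|v\|.$$
Now apply (\ref{convex}) to $U$ and $V$, and let $\eta\to0$. It follows that
$u$ and $v$ satisfy (\ref{convex}).

Thus $\frac12(\|x+y\|^q+\|x-y\|^q)\ge\|x\|^q+K^{-q}\|y\|^q$ for all
$x,y\in E$. Induction on the number of vectors gives $C_q(E)\le K$, and
Theorem~\ref{formula} completes the proof. \hfill$\Box$

\begin{corollary}
Let $X$ be $q$-uniformly convex with constant $K$, and let $G$ be a group of
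surjective isometries of $X$. Let $M$ be the metric space obtained from the
pseudometric $\inf_{g\in G}\|x-gy\|$ on $X$. Then $\Gamma_q(M)\le\frac34K$.
\end{corollary}

{\bf Proof.} Fix a representative $y_0$ of $x_0$. Choose representatives
$y_i$ of $x_i$ with $\|y_i-y_0\|\le(1+\eta)d(x_0,x_i)$. Apply
Lemma~\ref{star} to the vectors $U_i=y_i-y_0$. \hfill$\Box$

\medskip
The space $\cP_p(H)$ consists of the Borel probability measures on $H$ with
finite $p$-th moment. The distance between $\mu$ and $\nu$ is the minimum of
$\|Z-Z'\|_{L_p}$ over all pairs of random vectors with laws $\mu$ and $\nu$
(see \cite{villani}). These spaces are large: by A. Andoni, A. Naor and
O. Neiman \cite{ANN}, $\cP_p(\R^3)$ contains the $\frac1p$-snowflake of every
finite metric space almost isometrically.

\medskip
{\bf Proof of Theorem~\ref{wass}.} Let $\mu_0,\dots,\mu_3\in\cP_p(H)$. Glue
optimal couplings of $\mu_0$ with $\mu_1,\mu_2,\mu_3$ along their common
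marginal. We obtain random vectors $Z_0,\dots,Z_3$ with these laws such that
$U_i=Z_i-Z_0$ satisfies
$$\|U_i\|_{L_p}=d(\mu_0,\mu_i),\qquad\|U_i-U_j\|_{L_p}\ge d(\mu_i,\mu_j).$$
Using Gaussian variables, $L_p(H)$ embeds linearly and isometrically into a
scalar $L_p$ space. So Lemma~\ref{star} gives
$$\Gamma_{\max\{p,2\}}(\cP_p(H))\le\frac34\max\{1,(p-1)^{-\frac12}\}.$$

For the converse, fix a line in $H$ and identify it with $\R$. Let
$F\subseteq\ell_p^n$ be finite. Send $u\in F$ to the uniform measure on the
points $jt+u_j$, $1\le j\le n$, where $t$ is so large that these points
increase with $j$ for every $u\in F$. The monotone coupling is optimal on a
line, so this map multiplies all distances by $n^{-1/p}$. Hence
$\ell_p^n\in\cN(\cP_p(H))$ for all $n$. Theorem~\ref{main} now gives
$q(\cP_p(H))\ge\max\{p,2\}$. \hfill$\Box$

\section{The scaling parameter}

The proof of Lemma~\ref{local} uses compactness and gives no bound on $m$.
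This cannot be avoided.

\begin{theorem}\label{fast}
For every sequence $(K_n)$ of positive integers there is a metric space $M$
of metric cotype $2$ with the following property. For every $\Gamma$ and all
sufficiently large $n$, inequality (\ref{cotype}) with $p=q=2$ fails for
every even $m\le K_n$.
\end{theorem}

{\bf Proof.} Put $\theta_n=(3\sqrt{\log(n+2)})^{-1}$ and
$\frac1{r_n}=\frac12-\theta_n$. Then $\theta_n\to0$ and
$n^{\theta_n}\to\infty$. Let $F_n=\{0,\dots,K_n\}^n$ with the metric of
$\ell_{r_n}^n$. Choose an increasing sequence $(d_n)$ with $d_n$ at least the
diameter of $F_n$. Let $M$ be the disjoint union of the $F_n$, where points
of $F_n$ and $F_l$ with $l<n$ are at distance $d_n$. This is a metric space.

Let $E=(\R^k,\|\cdot\|)\in\cN(M)$ with $k\ge1$. Embed $Q_R\subseteq\Z^k$ into
$M$ with distortion at most $1+1/R$, and let $n(R)$ be the largest $n$ such
that the image meets $F_n$. The image has diameter at most $d_{n(R)}$. If it
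met two pieces, then two neighboring points of $Q_R$ would be sent to points
at distance $d_{n(R)}$. This is impossible for large $R$, because the
diameter of $Q_R$ tends to infinity. So the image lies in $F_{n(R)}$ for
large $R$. Since each piece is finite, $n(R)\to\infty$.

By D. Lewis \cite{lewis}, every subspace of $\ell_{r_n}^n$ of dimension at
most $3$ is $3^{\theta_n}$-isomorphic to a Euclidean space. In a Euclidean
quadrilateral, the sum of the squares of the diagonals is at most the sum of
the squares of the sides. Apply this to the images of $0,u,u+v,v$ and let
$R\to\infty$. We get
$$\|u+v\|^2+\|u-v\|^2\le2\|u\|^2+2\|v\|^2$$
for $u,v\in\Z^k$, and hence for all $u,v\in E$. Replacing $u,v$ by $u+v,u-v$
gives the reverse inequality. So $E$ is Euclidean, and
$\Gamma_2(M)\le\frac34$ by Theorem~\ref{formula}.

Now let $m\le K_n$ be even. The map $h(x)=(|x_1|,\dots,|x_n|)$ takes
$\Z_m^n$ into $F_n$. By Lemma~\ref{tent}, inequality (\ref{cotype}) for $h$
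implies $n/16\le\Gamma^2n^{2/r_n}$, that is, $\Gamma\ge n^{\theta_n}/4$. This
fails for large $n$. \hfill$\Box$

\medskip
Above the critical value, a polynomial scale suffices for weak metric
cotype. We combine Theorem~\ref{transfer} with a submultiplicativity argument
of the kind used in \cite{BMW,MN}.

\begin{theorem}\label{poly}
Let $1<p<q<\infty$ and $q>q(M)$. There are $\Gamma,c<\infty$ such that, for
every $n$, inequality (\ref{cotype}) holds with some even $m\le cn^c$.
\end{theorem}

{\bf Proof.} Choose $r$ with $\max\{p,q(M)\}<r<q$. By
Corollary~\ref{exponent} and Theorem~\ref{formula}, there is $C<\infty$ with
$C>C_r^{(p)}(\cN(M))$. Fix $N\ge2$ such that
$2(3C/2)^pN^{1-p/r}\le N^{1-p/q}$.

Apply Theorem~\ref{transfer} in dimension $N$, with $\eta=1$ and with the
pair from the proof of Theorem~\ref{formula} for cotype $r$. We get $l\ge1$
such that, for every finite abelian group $G$, every $f:G\to M$ and all
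$w_1,\dots,w_N\in G$,
$$\sum_{j\le N}D_f(2lw_j)^p\le
N^{1-\frac pq}l^p\,\Ex\,D_f\Big(\sum_{j\le N}2\epsilon_jw_j\Big)^p.$$
Here we took $\varphi(e_j)=2w_j$. The vector $2\epsilon$ can be written as a
sum of two dependent copies of $\delta$: use two equal signs where
$\epsilon_j\ne0$, and two opposite random signs elsewhere. So, with $k=2l$,
Minkowski's inequality gives the case $t=1$ of
\begin{equation}\label{tensor}
\sum_{j\le N^t}D_f(k^tw_j)^p\le
N^{t(1-\frac pq)}k^{tp}\,\Ex\,D_f\Big(\sum_{j\le N^t}\delta_jw_j\Big)^p.
\end{equation}
The general case follows by induction. Split the indices into $N$ blocks,
and apply the case $t-1$ to the elements $kw_j$ of each block. Then apply the
case $t=1$ to the $N$ random block sums.

Given $n$, choose $t\ge0$ with $N^{t-1}<n\le N^t$ and put $m=2k^t$. Then
$m\le2kn^{\log k/\log N}$. Use (\ref{tensor}), which is trivial for $t=0$, in
$G=\Z_m^n$ with $w_j=e_j$ for $j\le n$ and $w_j=0$ otherwise.

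It remains to pass from $\delta$ to $\epsilon$. Independently for each $j$,
choose one of the six rearrangements of $(1,1,-1)$ and $(1,0,0)$ uniformly at
random, and multiply it by $\delta_j$. This writes $\delta$ as a sum of three
copies of $\epsilon$. Hence
$\Ex\,D_f(\delta)^p\le3^p\,\Ex\,D_f(\epsilon)^p$, and (\ref{cotype}) holds
with $\Gamma=\frac32N^{1/p-1/q}$. \hfill$\Box$

\section{Further remarks}

Let $X$ be a Banach space and $E\in\cN(X)$. Then $E$ embeds isometrically
into an ultrapower of $X$. By a theorem of G. Godefroy and N. Kalton
\cite{GK}, it embeds there linearly and isometrically. So
$C_q(\cN(X))=C_q(X)$, and Theorem~\ref{formula} gives another proof of the
theorem of \cite{MN} that metric cotype and Rademacher cotype agree in Banach
spaces.

Theorems \ref{formula} and \ref{typeformula} also combine with Kwapie\'n's
theorem \cite{kwapien}. A metric space $M$ has both scaled Enflo type $2$ and
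metric cotype $2$ iff the members of $\cN(M)$ are uniformly isomorphic to
Euclidean spaces. Note that scaled Enflo type differs from Enflo type in
general metric spaces \cite{FXZDL}, and our results concern only the former.

The hypothesis $p>1$ in Theorem~\ref{formula} is necessary. Let
$M=\{0,1\}$, so that $\cN(M)$ is trivial. Let $f(x)=1$ if $\sum_jx_j$ is
congruent modulo $m$ to one of $0,\dots,\frac m2-1$, and $f(x)=0$ otherwise.
The left-hand side of (\ref{cotype}) is $n$, while
$$\Ex\,D_f(\epsilon)^p\le\frac2m\,\Ex\Big|\sum_j\epsilon_j\Big|\le
\frac{2\sqrt n}{m}.$$
Hence $\Gamma_q^{(1)}(M)=\infty$ for $q<2$. The same map shows that a space
with at least two points cannot satisfy (\ref{cotype}) for all $n$ when
$0<p=q\le1$. This suggests that, for $p=1$, the real line should be added to
$\cN(M)$.

\begin{question}
Let $M$ have at least two points and let $2\le q<\infty$. Is
$\Gamma_q^{(1)}(M)$ finite whenever $C_q^{(1)}(\cN(M))$ is finite?
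\end{question}

Theorems \ref{fast} and \ref{poly} leave one case undecided.

\begin{question}
Let $q(M)<q<\infty$. Does (\ref{cotype}) hold with $p=q$, with a constant
independent of $n$, and with $m$ bounded by a polynomial in $n$?
\end{question}

\end{document}
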